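\documentclass{article}
\usepackage{amssymb,amsmath,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\Z}{\mathbb{Z}}
\newenvironment{pf}{\noindent\emph{[Proof]}\par}{$\Box$\par\medskip}

\begin{document}
\title{A nontrivial word bounding a grope of class $n$ has length
superlinear in $n$\footnote{Mathematics subject classification 20F14,
20E05, 57K16, 57K20}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a nontrivial element of the $n$th term of the lower central
series of a free group has length at least $c\,n\log n/(\log\log n)^3$,
where $c>0$ is an absolute constant. Thus the girth of a free nilpotent
group is not linear in its class, and the lower bound that goes back to Fox
has the wrong order of growth. A bound of the same order follows for the
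number of double points of a curve which bounds a grope of class $n$ in a
surface with boundary. The method uses sets of disjoint subwords, which resemble the schemes
of disjoint moves used for knots by Gusarov and Conant.
\end{abstract}

\section{Introduction}
\subsection{Origins}
Let $F$ be a free group with finite basis $X$, and let $|w|$ be the reduced
length of $w\in F$. Put $\gamma_1=F$ and $\gamma_{n+1}=[\gamma_n,F]$. How
short can a nontrivial element of $\gamma_n$ be? In rank two call the answer
$\alpha(n)$. It is the girth of the Cayley graph of $F/\gamma_n$.

Magnus [M] showed that $\bigcap\gamma_n=1$, so $\alpha(n)\to\infty$. In 1953
Fox [F] obtained $\alpha(n)\geq n/2$ from the free differential calculus. The
constant has since been improved, but to my knowledge it has remained open
whether $\alpha(n)$ is bounded by a multiple of $n$. We show that it is not.

\subsection{The work of Gusarov and Conant}
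Gusarov [G] studies a knot by means of a \emph{scheme}, a collection of moves
with disjoint supports. An invariant of type $d$ has vanishing alternating
sum over any scheme of $d+1$ moves. Conant [C] uses this to prove that the
boundary of an embedded grope of class $n$ is $\lceil n/2\rceil$-trivial. He
passes to an extremal example, attaches a graph to it, and reads a supply of
disjoint moves off the Euler characteristic of the graph.

Our argument has some resemblance to this plan. For a word the natural
move is to delete a subword, as in [NS] and [KL]. If
$w=g_0s_1g_1\cdots s_{d+1}g_{d+1}$, and $w_\sigma$ is $w$ with the $s_i$,
$i\in\sigma$, deleted, then in the group ring $\Z F$
\begin{equation}\label{altsum}
\sum_\sigma(-1)^{|\sigma|}w_\sigma=g_0(s_1-1)g_1\cdots(s_{d+1}-1)g_{d+1}.
\end{equation}
A function $\varphi\colon F\to\Z$ has \emph{type $d$} if its linear extension
kills all these sums. Equivalently it kills $I^{d+1}$, where $I$ is the
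augmentation ideal. These are the polynomial maps of [P]. Our task is to
detect a word of length $L$ by a function whose type is much less than $L$.

\subsection{Gropes}
A loop in a space bounds a map of a grope of class $n$ exactly when it lies
in the $n$th lower central subgroup of the fundamental group [FT]. The reader
may take this as the definition. Our gropes need not be embedded. In these
terms we are asking how often an essential curve in a handlebody must cross
a complete system of meridian disks if it bounds a grope of class $n$.

\subsection{Incorporating some arithmetic}
Logarithms are to base $2$. The result, Theorem \ref{mainthm}, is that
\[
|w|\;\geq\;c\,\frac{n\log n}{(\log\log n)^3}\qquad(1\neq w\in\gamma_n).
\]
It holds more generally for $w\neq1$ in the finite index subgroup
\[
P_n=\{g\in F: g-1\in(2\Z F+I)^n\}.
\]
This contains $\gamma_n$, because $g-1\in I^n$ for $g\in\gamma_n$.

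Modulo $2$ no such bound is true: $x^{2^k}$ is invisible to all functions of
type less than $2^k$. The proof shows that repetition of this kind is the
only obstacle. In a well chosen finite quotient, any word breaks into a small
number of embedded arcs and of pieces that wind around embedded circles. We
then work modulo a high power of $2$, where winding $N$ times costs only
$\log N$.

\subsection{The work of Malestein, Putman, Elkasapy and Thom}
The best lower bound I know of is $\alpha(n)\geq n$, due to Malestein and
Putman [MP]. They also give a linear lower bound for the number of double
points of an essential curve in $\gamma_n$ of a surface with boundary.
Corollary \ref{surface} makes that bound superlinear as well.

Balanced commutators give $\alpha(n)=O(n^2)$. Elkasapy and Thom [ET] lowered
the exponent to about $1.441$, and Elkasapy [E] lowered it a little further.
I do not determine the true exponent. In particular I do not prove that
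$\alpha(n)\geq n^{1+\epsilon}$.

Several ingredients below have ancestors. The use of a branch vertex in
Lemma \ref{three} is close to the argument of [ET] that passing to the
commutator subgroup of a normal subgroup triples the girth. The halving in
Lemmas \ref{three} and \ref{isolate} is the usual device for Reed--Muller
codes and for hashing. Pinning a monomial in place from both ends is how
Magnus shows that his expansion is injective. Formula (\ref{mahler}) is a
Mahler series, used as modulus amplification is used in circuit complexity.

\subsection{Synopsis}
Section 2 collects standard facts and defines the graphs $\Gamma_t$.

Section 3 gives the three loop trick, which finds an extra move in any word
that is not a square.

Section 4 applies the trick to an extremal scheme, and so cuts an arbitrary
word into few plain pieces.

Section 5 gives the left/right trick, which turns plain pieces into a
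function that detects the word.

Section 6 proves the main theorem and its corollaries.

Section 7 discusses how far the bound can be improved.

\section{Functions of finite type and the graphs $\Gamma_t$}
\subsection{Depth}
A \emph{subword} always means a nonempty block of consecutive letters, in a
specified position. The Magnus expansion $x\mapsto1+\xi_x$ identifies
$\Z F/I^t$ with the ring of integer polynomials in the noncommuting variables
$\xi_x$, modulo terms of degree $\geq t$ ([M], [F]). In particular the
coefficient of a monomial of degree $d$ is a function of type $d$.

\begin{definition}
The \emph{depth} $\nu(g)$ is the least degree of a monomial with odd
coefficient in the expansion of $g-1$. For $t\geq1$ let $D_t$ be the normal
subgroup $\{g:\nu(g)\geq t\}=\{g:g-1\in I^t+2\Z F\}$.
\end{definition}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $g\neq1$ then $1\leq\nu(g)\leq|g|$ and $\nu(g^2)=2\nu(g)$.
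\item[(b)] The product of functions of types $d$ and $d'$ has type $d+d'$.
\item[(c)] A function of type $<t$ is constant modulo $2$ on cosets of $D_t$.
If $g\neq h$, there is a function of type $\nu(g^{-1}h)$ which is zero at $g$
and odd at $h$.
\item[(d)] If $w\in P_n$, and $\varphi$ has type $d\leq n$ with
$\varphi(1)=0$, then $2^{n-d}$ divides $\varphi(w)$.
\end{enumerate}
\end{lemma}

\begin{pf}
(a) Write $g=x_1^{e_1}\cdots x_r^{e_r}$ with $x_i\neq x_{i+1}$ and $e_i\neq0$.
Let $b_i$ be the largest power of $2$ dividing $e_i$. The monomial
$\xi_{x_1}^{b_1}\cdots\xi_{x_r}^{b_r}$ has coefficient
$\prod\binom{e_i}{b_i}$, which is odd. For the last assertion,
$g^2-1\equiv(g-1)^2$ modulo $2$, and the free algebra over $\Z/2$ has no zero
divisors.

(b) The diagonal map sends $I$ into $I\otimes\Z F+\Z F\otimes I$. So it sends
$I^{d+d'+1}$ into $I^{d+1}\otimes\Z F+\Z F\otimes I^{d'+1}$.

(c) The first statement is immediate. For the second, translate a suitable
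Magnus coefficient by $g^{-1}$. Translation preserves type.

(d) We have $w-1\in\sum_i2^iI^{n-i}$, and $\varphi$ kills the summands with
$i<n-d$.
\end{pf}

\subsection{The graphs}
Let $\Gamma_t$ have vertex set $F/D_t$, with one edge $(g,x)$ from $g$ to $gx$
for each vertex $g$ and each $x\in X$. A reduced word traces a path without
backtracking in $\Gamma_t$, starting at $1$. A subword traces a closed path
exactly when it lies in $D_t$, and in that case it has at least $t$ letters
by Lemma \ref{basic}(a).

\subsection{Forms}
A \emph{form of type $d$} is a function $\omega\colon F\times X\to\Z$ such that
each $\omega(\cdot,x)$ has type $d-1$. Let
$w=x_1^{\epsilon_1}\cdots x_L^{\epsilon_L}$ with $\epsilon_i=\pm1$. Let $g_i$
be the prefix of length $i-1$ if $\epsilon_i=1$, and of length $i$ if
$\epsilon_i=-1$. Thus the $i$th letter crosses the edge $(g_i,x_i)$. Put
\[
\int_w\omega=\sum_i\epsilon_i\,\omega(g_i,x_i)
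=\sum_{x\in X}\omega(\partial w/\partial x,\,x).
\]
Fox derivatives carry $I^{d+1}$ into $I^d$, so this is a function of $w$ of
type $d$.

Given forms $\omega_1,\ldots,\omega_m$ of types $d_1,\ldots,d_m$, set
$\varphi_0=1$ and $\varphi_j(w)=\int_w\varphi_{j-1}\omega_j$. By Lemma
\ref{basic}(b), the function
$\langle\omega_1,\ldots,\omega_m\rangle:=\varphi_m$ has type $\sum d_j$. It
vanishes at $1$. Explicitly,
\begin{equation}\label{iterated}
\langle\omega_1,\ldots,\omega_m\rangle(w)=
\sum\;\prod_{j=1}^m\epsilon_{i_j}\,\omega_j(g_{i_j},x_{i_j}),
\end{equation}
summed over $i_1\leq\cdots\leq i_m$, where $i_j=i_{j+1}$ is allowed only if
$\epsilon_{i_j}=-1$. We use (\ref{iterated}) as the definition when the
$\omega_j$ are arbitrary functions on $F\times X$.

\section{The three loop trick}
Put $m_1=3$, and $m_j=2^j$ for $j\geq2$. What matters is that
\begin{equation}\label{fivesixths}
\sum_{j\geq1}\frac1{m_j}=\frac56<1 .
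\end{equation}

\begin{lemma}\label{three}
Let $u$ be a cyclically reduced word which is not a square. There are
positive integers $t_1,\ldots,t_r$, where $r\geq0$, such that
\[
\nu(u)\leq1+t_1+\cdots+t_r,
\]
and such that for each $j$ the cyclic word $u$ can be cut into $m_j$
subwords, all lying in $D_{t_j}$.
\end{lemma}

\begin{pf}
Call an edge of $\Gamma_s$ \emph{odd} if $u$ crosses it an odd number of
times. If $\Gamma_1$ has an odd edge then $\nu(u)=1$, and we take $r=0$.
Otherwise let $t$ be the largest integer such that $\Gamma_t$ has no odd edge.
It exists because $u$ is embedded in $\Gamma_s$ for $s>|u|$. The mod $2$ chain
traced by $u$ in $\Gamma_t$ is zero, so its boundary is zero. Hence
$u\in D_t$.

Choose $x\in X$ such that
\[
Y=\{g\in F/D_{t+1}:(g,x)\mbox{ is odd in }\Gamma_{t+1}\}
\]
is nonempty. We shrink $Y$ to a point. Suppose the current set has at least
two elements, and let $s\leq t$ be the least value of $\nu(g^{-1}h)$ for
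distinct $g,h$ in it. The set lies in one coset of $D_s$. By Lemma
\ref{basic}(c), some function $\varphi$ of type $s$ takes both parities on it.
Replacing $\varphi$ by $1-\varphi$ if necessary, we may assume that $\varphi$
is odd on at most half of the set. Pass to that part, and repeat.

Number the sets so obtained as $Y=Y_r\supset\cdots\supset Y_0$, with
$|Y_0|=1$. Let $t_j$ be the value of $s$ used for $Y_j$. Then $|Y_j|\geq2^j$.
The product $\psi$ of the functions used has type $\sum t_j$. Its parity is
well defined on $F/D_{t+1}$, and it is odd at exactly one point of $Y$. Let
$\omega(\cdot,x)=\psi$, and let $\omega$ vanish on the other generators. Then
$\int_u\omega$ is odd, so $\nu(u)\leq1+\sum t_j$ by Lemma \ref{basic}(c).

Since $t_j\leq t$, the cyclic word $u$ traces a closed path in
$\Gamma_{t_j}$. The edges $(g,x)$, $g\in Y_j$, all project to one edge, which
is therefore crossed at least $2^j$ times. Each crossing gives a visit to the
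initial vertex of that edge. These visits are distinct because $u$ is
cyclically reduced. Cutting at $2^j$ of them proves the assertion for
$j\geq2$.

For $j=1$, consider the image of $u$ in $\Gamma_t$. It is a connected graph
with all valences at least $2$, and each of its edges is crossed a positive
even number of times. If its Euler characteristic were zero it would be a
circle, traversed an even number of times, and $u$ would be a square. So it
has a vertex of valence at least $3$. The edge ends at this vertex are used
at least $6$ times in all, so the vertex is visited at least $3$ times.
Cutting there gives three subwords in $D_t\subset D_{t_1}$.
\end{pf}

\section{Extremal schemes and the reduction to plain pieces}
\subsection{Plain pieces}
\begin{definition}
A reduced word is \emph{$(t,R)$-plain} if its image in $\Gamma_t$ is an
embedded arc or an embedded circle, with at most $R$ edges.
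\end{definition}

The word may go around the circle any number of times. Subwords and inverses
of plain words are plain. Since there is no backtracking, a plain word never
crosses an edge in both directions. The goal of this section is the
following.

\begin{lemma}\label{cut}
Let $w$ be a reduced word of sufficiently large length $L$, and let
$a=\lceil\log\log L\rceil$. There is a power of two $t\geq2$ such that $w$
can be cut into $S$ subwords, each $(t,2^at)$-plain, where
\[
St=O(aL/\log L).
\]
The threshold for $L$ and the implied constant are absolute.
\end{lemma}

\subsection{Choosing a scheme}
\begin{definition}
A \emph{scheme} on $w$ is a set of disjoint subwords of $w$, called its
\emph{intervals}, arranged into \emph{products} $v_1,\ldots,v_l$. Every
interval occurs as a factor exactly once, possibly inverted. The order of the
factors is arbitrary, but each $v_i$ must be nontrivial in $F$. The
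\emph{size} of the scheme is the number of intervals, and its \emph{value} is
$\sum\nu(v_i)$.
\end{definition}

The empty scheme is allowed. By Lemma \ref{basic}(a) every value is at most
$L$. For $\tau\geq1$ let $f(\tau)$ be the maximum over all schemes of
\[
\mbox{value}-\tau\cdot\mbox{size}.
\]
Among the maximizing schemes choose one whose intervals have least total
length, and let $k_\tau$ be its size. Using the same scheme for $\tau/2$ gives
\[
f(\tau/2)\geq f(\tau)+k_\tau\tau/2 .
\]
Let $J=\lfloor\frac12\log L\rfloor$, and add these inequalities for
$\tau=2,4,\ldots,2^J$. Since $0\leq f\leq L$, there is a $\tau$ for which
$k=k_\tau$ satisfies
\begin{equation}\label{scale}
k\tau\leq2L/J,\qquad\tau\leq\sqrt L .
\end{equation}
Fix this $\tau$ and its scheme.

Each product is cyclically reduced as written. Otherwise we could trim a
cancelling pair of letters from ends of intervals. This would keep the value,
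not increase the size, and reduce the total length. For a product $v$ let
$k_v$ be its number of intervals.

\begin{lemma}\label{exchange}
Let $v$ be one of the products. Suppose that $q$ disjoint subwords of the
cyclic word $v$ are arranged, possibly inverted, into nontrivial products
$z_1,\ldots,z_p$. Then $\sum\nu(z_i)\leq\nu(v)+q\tau$.
\end{lemma}

\begin{pf}
The $k_v$ junctions of $v$ divide the $q$ subwords into at most $q+k_v$
subwords of $w$ or their inverses. So replacing $v$ by the $z_i$ gives a
scheme whose size has grown by at most $q$. Now use maximality.
\end{pf}

\begin{lemma}\label{root}
Write a product as $v=u^e$, where $e\geq1$ is a power of $2$ and $u$ is not a
square. Let $b\geq0$ be the least integer with $|u|\leq2^b\tau$. Then
$\nu(u)\leq6(b+2)\tau$.
\end{lemma}

\begin{pf}
Apply Lemma \ref{three} to $u$. The cyclic word $v$ can be cut into $em_j$
subwords in $D_{t_j}$, and $\nu(v)=e\nu(u)$. By Lemma \ref{exchange},
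\[
t_j\leq\tau+\nu(u)/m_j .
\]
Also $t_j\leq|u|/m_j\leq|u|/2^j$ by Lemma \ref{basic}(a). Use the first
estimate for $j\leq b$ and the second for $j>b$. With (\ref{fivesixths}) this
gives
\[
\nu(u)\leq1+b\tau+\tfrac56\nu(u)+\tau,
\]
and the lemma follows.
\end{pf}

\subsection{Proof of Lemma \ref{cut}}
Let $t$ be the power of $2$ with
\[
16(a+2)\tau\leq t<32(a+2)\tau,
\]
and let $R=2^at$. ``Plain'' will mean $(t,R)$-plain. Call a subword an
\emph{arc} if it has no subword in $D_t$. An arc of length $\ell$ can be cut
into at most $1+\ell/R$ plain pieces.

The intervals leave at most $k+1$ gaps in $w$. A subword of a gap has depth at
most $\tau$, since it could be added to the scheme as a new product. So every
gap is an arc.

Now let $v$ be a product. From each of its intervals, repeatedly remove the
shortest prefix which has a subword in $D_t$. Such a prefix is an arc followed
by one letter, and whatever finally remains of the interval is an arc. If $q$
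prefixes are removed in all, Lemma \ref{exchange} gives $qt\leq\nu(v)+q\tau$,
so $q\leq2\nu(v)/t$. Therefore the intervals of $v$ can be cut into at most
\begin{equation}\label{crude}
k_v+4\nu(v)/t+|v|/R
\end{equation}
plain pieces. Take $u,e,b$ as in Lemma \ref{root}. There are three cases.

\medskip\noindent\emph{Case 1: $b>a$.}

Here $|u|>2^{b-1}\tau$. By Lemma \ref{root},
\[
\frac{\nu(v)}{|v|}=\frac{\nu(u)}{|u|}\leq\frac{6(b+2)}{2^{b-1}}
\leq\frac{6(a+3)}{2^a}.
\]
So (\ref{crude}) is at most $k_v+(24a+73)|v|/R$.

\medskip\noindent\emph{Case 2: $b\leq a$ and $e=1$.}

Here $\nu(v)\leq6(a+2)\tau<t$, so (\ref{crude}) is at most $5k_v+|v|/R$.

\medskip\noindent\emph{Case 3: $b\leq a$ and $e\geq2$.}

Let $u$ be a power of $u_0$, where $u_0$ is not a proper power. We claim that
any subword of the periodic word $\cdots u_0u_0u_0\cdots$ which lies in $D_t$
has length divisible by $|u_0|$.

If not, we have $(yz)^iy\in D_t$ for some $i\geq0$, where $yz$ is a cyclic
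permutation of $u_0$ and $y,z$ are nonempty. Modulo $D_t$, the element $y$ is
then a power of $yz$, so it commutes with $z$. Thus $yzy^{-1}z^{-1}\in D_t$.
This commutator is nontrivial: $yz$ and $zy$ are reduced words, and they are
different because $u_0$ is not a proper power. The cyclic word $v$ contains
$e$ copies of $y$ and $e$ copies of $z$, all disjoint. Arrange them into $e/2$
commutators. Lemma \ref{exchange} gives $et/2\leq e\nu(u)+2e\tau$. Hence
\[
t\leq2\nu(u)+4\tau\leq(12a+28)\tau,
\]
contrary to the choice of $t$. This proves the claim.

Let $N$ be the order of $u_0$ in $F/D_t$. By the claim, two vertices of the
periodic path coincide in $\Gamma_t$ exactly when their distance along it is a
multiple of $N|u_0|$. So its image is an embedded circle. If this circle has
at most $R$ edges, every interval of $v$ is plain. If it has more, every
subword of length at most $R$ is plain. Either way $k_v+|v|/R$ pieces suffice.

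\medskip
Adding over the gaps and the products gives $S\leq6k+1+(24a+73)L/R$. By
(\ref{scale}),
\[
St\leq32(a+2)\left(\frac{12L}{J}+\sqrt L\right)+(24a+73)\frac{L}{2^a}
=O\!\left(\frac{aL}{\log L}\right).\qquad\Box
\]

\section{Description of the left/right trick}
In this section $t\geq2$ is a power of $2$ and $a\geq0$ is an integer.
``Plain'' means $(t,2^at)$-plain. Put
\[
T=2(a+7)t .
\]

\subsection{Isolating an edge}
\begin{lemma}\label{isolate}
Let $Z\subset\Gamma_t$ be a union of at most four embedded arcs or circles,
each with at most $2^at$ edges. Let $E$ be an edge of $Z$. There is a form of
type $T$ which is odd on every lift of $E$ to $F\times X$, and even on every
lift of every other edge of $Z$.
\end{lemma}

\begin{pf}
Let $E=(g,x)$. The vertices $h\neq g$ of $Z$ fall into the sets
\[
V_j=\{h:t/2^{j+1}\leq\nu(g^{-1}h)<t/2^j\},\qquad0\leq j<\log t .
\]
Along a path without backtracking, vertices in the same coset of $D_s$ are at
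least $s$ steps apart. Taking $s=t/2^{j+1}$ gives
\[
|V_j|\leq4(1+2^{a+j+1})\leq2^{a+j+4}.
\]

Consider the functions of type $<t/2^j$ which are even at $g$. Their
reductions modulo $2$ form a vector space of functions on $F/D_t$. By Lemma
\ref{basic}(c), evaluation at any $h\in V_j$ is a nonzero linear functional on
this space. By averaging, given any subset of $V_j$, one of these functions is
odd on at least half of it. So we can choose $a+j+5$ of them such that at each
point of $V_j$ at least one is odd.

Let $\psi$ be the product of $1-\varphi$ over all the chosen functions
$\varphi$, for all $j$. Its parity is well defined on $F/D_t$. It is odd at $g$
and even at the other vertices of $Z$. Its type is at most
\[
\sum_{j\geq0}(a+j+5)\,t/2^j=(2a+12)t<T .
\]
Take $\omega(\cdot,x)=\psi$, and let $\omega$ vanish on the other generators.
\end{pf}

\subsection{The left/right trick}
Lemma \ref{isolate} controls a form on only four pieces of a word. The point
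of the trick is that this is enough.

\begin{lemma}\label{detect}
Let $w\in P_n$ be a reduced word of length $L>0$ which can be cut into $S$
plain subwords. Then
\[
n\leq4(a+7)\,St\,\log\left(2+\frac{4L}{St}\right).
\]
\end{lemma}

\begin{pf}
\emph{Phase I: the marks.} Cut $w$ into \emph{left pieces} by repeatedly
removing the longest plain prefix. Independently, cut it into \emph{right
pieces} by repeatedly removing the longest plain suffix. Since subwords of
plain words are plain, there are at most $S$ pieces of each kind. Mark the
first letter of every left piece and the last letter of every right piece. Let
$s_1<\cdots<s_m$ be the marked positions, so $m\leq2S$. Let $E_j$ be the edge
of $\Gamma_t$ crossed at $s_j$.

Plainness depends only on the image. So if $s_j$ begins a left piece, the
preceding left piece does not cross $E_j$, for otherwise it could have been
prolonged. Likewise, if $s_j$ ends a right piece, the following right piece
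does not cross $E_j$.

Let $W_j$ be the union of the left piece and the right piece that contain
$s_j$. A left piece cannot contain the last letters of two consecutive right
pieces, since the second of them could then be prolonged to the left. So each
left piece contains at most two marks, and similarly for right pieces.
Therefore
\begin{equation}\label{windows}
\sum_j|W_j|\leq4L .
\end{equation}

\emph{Phase II: a nonzero integer.} Apply Lemma \ref{isolate} to $E_j$ and the
images of the following pieces: the two that make up $W_j$, the preceding left
piece, and the following right piece, when these exist. Call the resulting
form $\omega_j$, and let $\chi_j$ be its parity, with values in
$\{0,1\}\subset\Z$. Put
\[
M=\langle\chi_1,\ldots,\chi_m\rangle(w).
\]
Consider a nonzero term $i_1\leq\cdots\leq i_m$ of the sum (\ref{iterated})
for $M$.

We claim that $i_j\geq s_j$ whenever $s_j$ begins a left piece. This is clear
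for the first piece. Suppose it holds for the mark $s_{j'}$ that begins the
preceding left piece. Then $i_j\geq i_{j'}\geq s_{j'}$. But $\chi_j$ vanishes
all along that piece, so $i_j\geq s_j$. Symmetrically, $i_j\leq s_j$ whenever
$s_j$ ends a right piece. As the $i_j$ are nondecreasing, it follows that
$i_j\in W_j$ for every $j$.

Thus the letter at $i_j$ crosses $E_j$. It lies in a common plain piece with
$s_j$, so $\epsilon_{i_j}=\epsilon_{s_j}$. Hence every nonzero term equals
$\prod_j\epsilon_{s_j}$, and there is no cancellation. The term with all
$i_j=s_j$ does occur. Two crossings of $E_j$ in the same direction are at least
$t$ letters apart. We conclude that
\begin{equation}\label{size}
1\leq|M|\leq\prod_j\left(1+|W_j|/t\right).
\end{equation}

\emph{Phase III: divisibility.} For an integer $y$, the binomial expansion of
$(1-2)^y$ gives the $2$-adically convergent series
\begin{equation}\label{mahler}
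\frac{1-(-1)^y}{2}=\sum_{k\geq1}(-2)^{k-1}\binom yk .
\end{equation}
Substituting this in the finite sum (\ref{iterated}), we get
\[
M=\sum_{k_1,\ldots,k_m\geq1}(-2)^{K-m}
\left\langle\binom{\omega_1}{k_1},\ldots,\binom{\omega_m}{k_m}\right\rangle(w),
\qquad K=\sum_jk_j .
\]
The form $\binom{\omega_j}{k}$ is integer valued. It has type $kT$, because its
product with $k!$ does by Lemma \ref{basic}(b). So each bracket is a function
of type $KT$ which vanishes at $1$. By Lemma \ref{basic}(d), the corresponding
term has $2$-adic valuation at least
\[
K-m+\max(0,\,n-KT)\;\geq\;n/T-m .
\]
Since $M$ is a nonzero integer, $n/T-m\leq\log|M|$.

By (\ref{size}), (\ref{windows}) and concavity,
\[
\frac nT\leq\sum_{j=1}^m\log\left(2+\frac{2|W_j|}t\right)
\leq m\log\left(2+\frac{8L}{mt}\right)
\leq2S\log\left(2+\frac{4L}{St}\right).
\]
The last step uses that $s\log(2+A/s)$ is increasing in $s$ for $A>0$.
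\end{pf}

\section{The Main Theorem}
\begin{theorem}\label{mainthm}
There is an absolute constant $c>0$ such that, for $n\geq4$, every nontrivial
$w\in P_n$ satisfies
\[
|w|\geq c\,\frac{n\log n}{(\log\log n)^3}.
\]
In particular this holds for every nontrivial $w\in\gamma_n$, and
$\alpha(n)/n\to\infty$.
\end{theorem}

\begin{pf}
Let $L=|w|$. Suppose first that $L$ exceeds a large absolute constant $L_0$.
Take $a,t,S$ from Lemma \ref{cut}, so that $St\leq CaL/\log L$ with $C\geq1$
absolute. The bound in Lemma \ref{detect} is increasing in $St$. Hence
\[
n\leq4(a+7)\,\frac{CaL}{\log L}\,\log\left(2+\frac{4\log L}{Ca}\right)
=O\!\left(\frac{L(\log\log L)^3}{\log L}\right).
\]
In particular $n\leq L$, if $L_0$ is large. The function
$\log y/(\log\log y)^3$ is eventually increasing, so the theorem follows for
$L>L_0$ and $n$ large.

Up to renaming the generators there are finitely many nontrivial words of
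length at most $L_0$. Each has a nonzero Magnus coefficient of positive degree,
so by Lemma \ref{basic}(d) it lies in only finitely many $P_n$. Thus only
boundedly many values of $n$ remain, and we cover them by decreasing $c$.
\end{pf}

\begin{corollary}
Suppose a closed curve in a handlebody is not null-homotopic and bounds a
grope of class $n\geq4$. Then it meets any complete system of meridian disks
transverse to it in at least $c\,n\log n/(\log\log n)^3$ points.
\end{corollary}

\begin{pf}
The intersections spell a word which represents a nontrivial element of
$\gamma_n$.
\end{pf}

\begin{corollary}\label{surface}
Let $\Sigma$ be a compact connected surface with nonempty boundary, whose
fundamental group has rank $r$. Suppose a generic closed curve with $i$ double
points is not null-homotopic and lies in $\gamma_n(\pi_1\Sigma)$, $n\geq4$.
Then
\[
2i+1\geq\frac{c}{2r}\cdot\frac{n\log n}{(\log\log n)^3}.
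\]
\end{corollary}

\begin{pf}
As in [MP], we find a basis in which the curve is short. Take the double
points and one further point of the curve as vertices, so that the curve has
$2i+1$ edges. Extend this to a cell decomposition of $\Sigma$ without
subdividing these edges. Form the dual graph, with one extra vertex lying
across all the boundary edges, and choose a spanning tree rooted at the extra
vertex. Collapsing the faces in order from the root retracts $\Sigma$ onto the
graph $H$ made of the edges which the tree does not cross.

Suppose the tree crosses an edge. The faces beyond that edge, glued along the
tree, form a polygon. The edge is homotopic rel endpoints to the rest of the
boundary of this polygon, which is a path in $H$ using each edge at most twice.
Now collapse a maximal tree of $H$, leaving $r$ loops. In the resulting basis
each edge of the curve contributes at most $2r$ letters. Apply Theorem
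\ref{mainthm}.
\end{pf}

\section{How sharp is the bound?}
The subgroup $P_n$ in Theorem \ref{mainthm} cannot be enlarged to $D_n$. If $N$
is a power of $2$, then $x^N$ has length and depth $N$. It does not help to
exclude powers. For distinct generators $x,y$, the commutator $[x^N,y^N]$ has
length $4N$ and depth $2N$, since its leading term modulo $2$ is
$\xi_x^N\xi_y^N+\xi_y^N\xi_x^N$. So the higher powers of $2$ in Phase III are
needed.

For $\gamma_n$ itself, Theorem \ref{mainthm} and the construction of [ET] give
\[
c\,\frac{n\log n}{(\log\log n)^3}\leq\alpha(n)\leq C\,n^{1.45}.
\]
I do not claim that the lower bound is sharp. Its factor $\log n$ is the number
of scales available in (\ref{scale}), from which the proof selects only one.
Whether $\alpha(n)\geq n^{1+\epsilon}$ for some $\epsilon>0$ and all large $n$
is left open.

\bigskip
\footnotesize
\setlength{\parindent}{0pt}\setlength{\parskip}{.5em}
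{\bf Bibliography}

[C] J. Conant, \emph{A knot bounding a grope of class $n$ is
$\lceil\frac n2\rceil$-trivial}, arXiv preprint, 1999

[E] A. Elkasapy, \emph{A new construction for the shortest non-trivial element
in the lower central series}, arXiv preprint, 2016

[ET] A. Elkasapy and A. Thom, \emph{On the length of the shortest non-trivial
element in the derived and the lower central series}, J. Group Theory {\bf 18}
(2015), 793--804

[F] R. H. Fox, \emph{Free differential calculus I}, Ann. of Math. {\bf 57}
(1953), 547--560

[FT] M. Freedman and P. Teichner, \emph{4-manifold topology II: Dwyer's
filtration and surgery kernels}, Invent. Math. {\bf 122} (1995), 531--557

[G] M. Gusarov, \emph{On $n$-equivalence of knots and invariants of finite
degree}, Adv. Soviet Math. {\bf 18}, Amer. Math. Soc., 1994, 173--192

[KL] E. Kalfagianni and X.-S. Lin, \emph{Regular Seifert surfaces and Vassiliev
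knot invariants}, preprint, 1998

[M] W. Magnus, \emph{Beziehungen zwischen Gruppen und Idealen in einem
speziellen Ring}, Math. Ann. {\bf 111} (1935), 259--280

[MP] J. Malestein and A. Putman, \emph{On the self-intersections of curves deep
in the lower central series of a surface group}, Geom. Dedicata {\bf 149}
(2010), 73--84

[NS] K. Y. Ng and T. Stanford, \emph{On Gusarov's groups of knots}, Math. Proc.
Cambridge Philos. Soc. {\bf 126} (1999), 63--76

[P] I. B. S. Passi, \emph{Group rings and their augmentation ideals}, Lecture
Notes in Math. {\bf 715}, Springer, 1979

\end{document}
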